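\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbf C}
\newcommand{\n}{\mathbf n}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newenvironment{state}[1]{\par\medskip\noindent\textbf{#1}\ \itshape}{\par\medskip}

\title{Stable minimal hypersurfaces on one side of a cylindrical cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\C_0\subset\R^{n+1}$ be any minimal hypercone with an isolated singularity. We show that a stable minimal hypersurface of finite density at infinity which lies on one side of $\C=\C_0\times\R^\ell$ is a finite union of leaves $\lambda S\times\R^\ell$ of the Hardt--Simon foliation. This answers a question of L.~Simon. If the density is less than twice that of $\C$, stability can be dropped. Neither result assumes that $\C_0$ is stable or minimizing, strictly or otherwise. We also show that the tangent cones at infinity of a connected stable minimal hypersurface of finite density have multiplicity one, whatever their singular sets.
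\end{abstract}

\maketitle

\section*{Introduction}

Let $\C_0$ be a minimal hypercone with an isolated singularity, and let $M$ be a complete minimal hypersurface of finite density at infinity on one side of $\C=\C_0\times\R^\ell$. Simon \cite{Sim21} proved that $M$ is invariant under translations in $\R^\ell$ if both $M$ and $\C_0$ are strictly stable, and he asked whether stability of $M$ would be enough. Edelen and Sz\'ekelyhidi \cite{ES24} showed that $M$ is a leaf of the Hardt--Simon foliation if its density is less than twice that of $\C$ and $\C_0$ is strictly stable and strictly minimizing. Here we answer Simon's question affirmatively (Theorem 1.4), and we remove from both results every hypothesis on $\C_0$ except that its singularity is isolated (Theorems 1.4 and 1.5).

The paper is arranged as follows. The results are stated in \S1. In \S2 we check that the existence of $M$ forces the foliation to exist. In \S3 we derive the differential inequalities satisfied on $M$ by $u=\log\lambda$, where $\lambda$ is the leaf parameter, and in \S4 we show that $u$ grows at most logarithmically. If the leaves approach $\C_0$ like $|x|^\gamma$, they carry a natural weight whose volume growth is that of a space of dimension
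\[
m=n+2\gamma .
\]
For $m>0$, which includes the setting of \cite{ES24}, one barrier shows that $u$ is constant when $M$ has the density of $\C$ (\S5). For $m\le0$ that barrier does not exist, and we use a two-point maximum principle instead (\S6). In \S7 we prove the multiplicity one theorem, by means of an energy decay estimate for harmonic functions, and in \S8 we deduce the main theorem.

\section{Main Results}

Throughout, $\C_0\subset\R^{n+1}$ is a smooth embedded minimal hypercone, not a hyperplane, with $\overline\C_0\setminus\C_0=\{0\}$. Then $n\ge3$ and the link $\Sigma=\C_0\cap\mathbb S^n$ is connected. Let $U_+$ be one of the two components of $\R^{n+1}\setminus\overline\C_0$. For $\ell\ge1$ put
\[
N=n+\ell,\qquad \C=\C_0\times\R^\ell,\qquad U=U_+\times\R^\ell .
\]
Points of $\R^{N+1}$ are written $X=(x,y)$, and $r=|x|$. The \emph{axis} is $\{0\}\times\R^\ell$. Closed and open balls are denoted $B_\rho(X)$ and $\breve B_\rho(X)$, the centre being omitted if it is $0$. We write $\mu$ for $N$-dimensional Hausdorff measure, $|M|$ for the multiplicity one varifold of $M$, and
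\[
\Theta(V)=\lim_{R\to\infty}\mu_V(B_R)/(\omega_NR^N)
\]
for the density at infinity of a stationary varifold $V$.

By a \emph{stable minimal hypersurface of finite density} we mean a nonempty smooth embedded hypersurface $M\subset\R^{N+1}$ such that $|M|$ is stationary, $\sing M=\overline M\setminus M$ has zero $(N-2)$-dimensional measure, and
\begin{gather*}
\int_M|A_M|^2\zeta^2\,d\mu\le\int_M|\nabla\zeta|^2\,d\mu\qquad\text{for all }\zeta\in C^1_c(M),\tag*{1.1}\\
\Theta(|M|)<\infty. \tag*{1.2}
\end{gather*}
All regular points of $\overline M$ are understood to belong to $M$. A complete embedded minimal hypersurface with Euclidean volume growth is closed, so the hypersurfaces of \cite{Sim21} are included.

We say that $\C_0$ is \emph{minimizing in $\overline U_+$} if the perimeter of $U_+$ cannot be decreased by removing a bounded subset. In that case the theorem of Hardt and Simon \cite[Theorem 2.1]{HS85}, in the one-sided form of \cite{Lin87} and \cite[Theorem 3.1]{Liu19}, gives a smooth, connected, properly embedded minimal hypersurface $S\subset U_+$ such that
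\[
\begin{gathered}
\dist(0,S)=1,\quad S\text{ is asymptotic to }\C_0\text{ with multiplicity one, and}\\
\text{each ray }\{tx:t>0\},\ x\in U_+,\text{ meets }S\text{ exactly once, transversely.}
\end{gathered}\tag*{1.3}
\]
The \emph{leaves} $\lambda S\times\R^\ell$, $\lambda>0$, foliate $U$.

\begin{state}{1.4 Theorem (Liouville theorem).}
Let $M\subset U$ be a stable minimal hypersurface of finite density. Then $\C_0$ is minimizing in $\overline U_+$, and
\[
M=(\lambda_1S\cup\dots\cup\lambda_qS)\times\R^\ell
\]
for some $0<\lambda_1<\dots<\lambda_q$.
\end{state}

Every such union is stable, so this is a complete classification. It follows from the next two theorems.

\begin{state}{1.5 Theorem.}
Let $V\ne0$ be a stationary integral $N$-varifold in $\R^{N+1}$ with $\spt V\subset\overline U$ and $\Theta(V)<2\Theta(|\C|)$. Then either $V=|\C|$, or $\C_0$ is minimizing in $\overline U_+$ and $V=|\lambda S\times\R^\ell|$ for some $\lambda>0$.
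\end{state}

\begin{state}{1.6 Theorem.}
Let $M\subset\R^{N+1}$, $N\ge3$, be a connected stable minimal hypersurface of finite density. Then every tangent cone of $M$ at infinity has multiplicity one.
\end{state}

A sum of two leaves shows that the density bound in 1.5 is sharp. Theorem 1.6 involves no one-sidedness and no restriction on the tangent cones. For a cone with an isolated singularity, it is a consequence of the fact that $M$ has only one end; see Cao, Shen and Zhu \cite{CSZ97} and Li and Wang \cite[Lemma C.1]{LW22}. For a cone such as $\C$, counting ends is not enough, because sheets joined near the axis can belong to the same end.

\medskip\noindent\textbf{Remark.} Two natural extensions are not proved here. We do not remove the hypothesis 1.2, and we do not treat cross-sections $\C_0$ with singular link. For an arbitrary minimizing hypercone, Wang \cite{Wan24} proved that a foliation exists. Its uniqueness among minimizing boundaries is asserted in a preprint of Lohkamp \cite{Loh18}, which we do not use, and is listed as open in \cite{NNS26}.

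\section{Preliminaries concerning $M$}

We use three maximum principles for stationary integral $N$-varifolds $V,W$ in an open subset of $\R^{N+1}$. Here $D$ is the ambient derivative and $\tr_P$ is the trace over a hyperplane $P$.

\medskip\noindent\textbf{2.1} (a) \cite[Theorem 1]{Whi10} If $F$ is smooth, $F|\spt V$ has a local minimum at $X$, and $DF(X)\neq0$, then $\tr_PD^2F(X)\ge0$ for $P=DF(X)^\perp$.

(b) \cite{SW89} If $\Gamma$ is a connected smooth minimal hypersurface and $\spt V$ lies locally on one side of $\Gamma$, then $\Gamma$ is either contained in $\spt V$ or disjoint from it.

(c) \cite{Ilm96} If $\spt V\cap\spt W$ has zero $(N-2)$-dimensional measure, then it is empty.

\medskip
If $|\Gamma|$ is stationary and $\Gamma\subset\spt V$, then $V-|\Gamma|$ is again a stationary integral varifold.

\begin{state}{2.2 Lemma.}
A stationary integral varifold $V$ in $\R^{N+1}$ with $\spt V\subset\overline U$ has the form $q|\C|+W$, where $q\ge0$ is an integer and $\spt W\subset U$. If $V\ne0$ and $\Theta(V)<\infty$, then the tangent cone of $V$ at infinity is a positive integer multiple of $|\C|$.
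\end{state}

\begin{proof}
Take the largest $q$ for which $W=V-q|\C|$ is an integral varifold. Then $\spt W$ misses $\C$ by 2.1(b), and it misses the axis by 2.1(c), since $\ell<N-2$. If $V$ is a cone, so is $W$, and $0\notin\spt W$ forces $W=0$. Apply this to the tangent cones at infinity.
\end{proof}

Let $\cV$ be the set of stationary integral varifolds $V$ with $\spt V\subset U$ and $\Theta(V)=\Theta(|\C|)$. It is invariant under dilations and under translations along the axis. By 2.2, a varifold as in Theorem 1.5 is either $|\C|$ or a member of $\cV$. Monotonicity, Allard's theorems \cite{All72} and 2.2 give the following compactness property.

\medskip\noindent\textbf{2.3} If $V_k\in\cV$ and the supports all meet a fixed ball, then a subsequence converges either to $|\C|$ or to a member of $\cV$, and the supports converge locally in Hausdorff distance. If the limit is $|\C|$, then over each compact subset of $\C$ the supports are eventually single normal graphs of positive functions, which tend smoothly to zero.

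\begin{state}{2.4 Lemma.}
If $\cV\ne\emptyset$, then $\C_0$ is minimizing in $\overline U_+$.
\end{state}

\begin{proof}
Let $M$ be the support of a member of $\cV$. Removing a bounded set $K\subset U$ of finite perimeter changes the perimeter of $U$ by
\[
e(K)=\mu(\partial^*K\cap U)-\mu(\partial^*K\cap\C).
\]
Suppose the lemma is false. Taking the product of a competitor with a large ball of $\R^\ell$ and rescaling, we find that the minimum of $e$ among subsets of $U\cap B_1$ is negative. Let $K$ be a minimizer, identified with its support. Intersection with $B_1$ does not increase perimeter, so $\partial K$ is locally area minimizing in $U$.

Since $e(K)<0$, $\partial^*K$ contains a point of $\C$. As $t\downarrow0$ the graphs $tM$ sweep out a one-sided neighbourhood of this point, so some $tM$ meets $K$. Since $0\notin M$, there is a largest such $t$. For this $t$, the set $tM$ misses the interior of $K$ and meets $\partial K$ in a compact subset of $U$. By 2.1(c) this subset contains a regular point of $\partial K$, and by 2.1(b) it contains a whole component of the regular part of $\partial K\cap U$. That component has compact closure in $U$, so it defines a nonzero stationary varifold of compact support in $\R^{N+1}$. This is impossible.
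\end{proof}

In \S\S3--6 we may therefore assume that $S$ as in 1.3 is given.

\section{Preliminaries concerning $\C_0$ and $\C$}

Fix $\omega_0\in\Sigma$. Let $\varphi>0$ be the first eigenfunction of $\Delta_\Sigma+|A_\Sigma|^2$, with $\varphi(\omega_0)=1$, extended to be homogeneous of degree zero. As $\C_0$ is stable and not flat, there are exponents
\[
\gamma^-\le-\tfrac{n-2}2\le\gamma^+<0,\qquad \gamma^++\gamma^-=2-n,
\]
such that the Jacobi operator of $\C_0$ sends $r^a\varphi$ to $(a-\gamma^+)(a-\gamma^-)r^{a-2}\varphi$. Outside a compact set, $S$ is the normal graph of a function $v_S>0$ on $\C_0$. For one of $\gamma=\gamma^\pm$ we have
\[
v_S(Rx)/v_S(R\omega_0)\to r^\gamma\varphi\quad\text{in }C^\infty_{\rm loc}(\C_0)\text{ as }R\to\infty. \tag*{3.1}
\]
This is contained in the asymptotic analysis of \cite{HS85}, and we recall the reason. By Harnack's inequality the quotients subconverge to positive Jacobi fields. By separation of variables these have the form $(c_-r^{\gamma^-}+c_+r^{\gamma^+})\varphi$ with $c_\pm\ge0$. The logarithmic derivative of such a field in $\log r$ is strictly increasing wherever it lies in $(\gamma^-,\gamma^+)$. So for large $r$ the function $r\partial_r\log v_S(r\omega_0)$ can cross a given value in that interval only upwards. Hence it has a limit, which must be $\gamma^-$ or $\gamma^+$.

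Define $\lambda=\lambda(X)$ on $U$ by $x\in\lambda S$, and put
\[
u=\log\lambda,\qquad \n=Du/|Du|,\qquad \psi=|Du|^{-1}=x\cdot\n,\qquad b=D_\n\psi,\qquad m=n+2\gamma .
\]
In \S\S3--6, $\nabla$, $\Delta$ and $A$ denote the gradient, Laplacian and second fundamental form of the leaves. Since $\psi$ is homogeneous of degree one, $b=1-x\cdot\nabla\log\psi$. On the end of $S$, $\psi$ equals $v_S-r\partial_rv_S$ times the inner product of the normals of $S$ and $\C_0$. Thus 3.1 and homogeneity give
\[
\begin{gathered}
\lambda\le r,\qquad \psi\le\min\{r,C\lambda\},\qquad r|\nabla\log\psi|+r|A|+|b|\le C,\\
\psi/r\to0\quad\text{and}\quad b\to1-\gamma\qquad\text{as }r/\lambda\to\infty .
\end{gathered}\tag*{3.2}
\]
For a smooth function $f$ on an open subset of $U$, set
\[
\begin{gathered}
\cL f=\Delta f+2\nabla\log\psi\cdot\nabla f,\qquad \cQ f=\cL f+b|\nabla f|^2,\\
E(f)=\psi|Df|\,\bigl(|D^2f|+r^{-1}|D_xf|+|Df|^2\bigr).
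\end{gathered}\tag*{3.3}
\]
The leaves are minimal, so $\Delta f$ is the trace of $D^2f$ over their tangent planes. In particular
\[
\begin{gathered}
\cL|y|^2=2\ell,\qquad \cL r^2=2(n+2)-4b,\qquad |\nabla r^2|^2=4(r^2-\psi^2),\\
\cL r^a=\bigl(a(a+m-2)+o(1)\bigr)r^{a-2}\qquad\text{as }r/\lambda\to\infty .
\end{gathered}\tag*{3.4}
\]

\begin{state}{3.5 Lemma.}
Suppose $\psi|Df|\le\frac12$ at $X\in U$, and let $P=D(u-f)(X)^\perp$. The following hold at $X$, with $C=C(\C)$.

{\rm(i)} $P$ is within $C\psi|Df|$ of the tangent plane of the leaf, and
\[
\bigl|\tr_PD^2u+2\nabla\log\psi\cdot\nabla f+b|\nabla f|^2\bigr|\le CE(f).
\]

{\rm(ii)} Let $V\in\cV$. If $(u-f)|\spt V$ has a local minimum at $X$, then $\cQ f\le CE(f)$. If it has a local maximum at $X$, then $\cQ f\ge-CE(f)$.
\end{state}

\begin{proof}
Differentiating $Du=\n/\psi$ gives, for $\tau$ tangent to the leaf,
\[
D^2u(\tau,\tau)=\frac{A(\tau,\tau)}\psi,\qquad D^2u(\tau,\n)=-\frac{\tau\cdot\nabla\psi}{\psi^2},\qquad D^2u(\n,\n)=-\frac b{\psi^2}.
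\]
Write the unit normal of $P$ as $c\n+\xi$ with $\xi\perp\n$. Since $\tr A=0$,
\[
\tr_PD^2u=-b\,\frac{|\xi|^2}{\psi^2}+2c\,\frac{\xi\cdot\nabla\psi}{\psi^2}-\frac{A(\xi,\xi)}\psi .
\]
This normal is the direction of $\n-\psi Df$. So, with $\eps=\psi|Df|$, we have $c=1+O(\eps)$ and $\xi=-(1+O(\eps))\psi\nabla f$, where both factors are scalars. As $\nabla\psi$ and $A$ involve only the $x$-directions, (i) follows from 3.2. Also $\tr_PD^2f=\Delta f+O(\eps|D^2f|)$. Hence $\tr_PD^2(u-f)=-\cQ f+O(E(f))$, and (ii) follows from 2.1(a).
\end{proof}

Barriers obtained by perturbing the leaves, and functions like those in part (i) of the next lemma, were used by Sz\'ekelyhidi \cite{Sze21} and in \cite[\S3]{ES24}. Call a smooth function $\chi(x)$ on $U_+$ \emph{admissible of degree $a$} if it is homogeneous of degree $a$ and equals a constant multiple of $r^a$ where $r/\lambda$ is large. Such a function satisfies $|D^j\chi|\le Cr^{a-j}$ for $j=0,1,2$.

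\begin{state}{3.6 Lemma.}
{\rm(i)} If $a>\max\{0,2-m\}$, there is an admissible $\chi$ of degree $a$ with $\cL\chi\ge r^{a-2}$.

{\rm(ii)} If $m\le0$ and $G>0$, there is an admissible $\chi_G\ge0$ of degree $2$ with $\cL\chi_G\le1$, such that $\chi_G=Gr^2$ where $r/\lambda$ is large.
\end{state}

\begin{proof}
It suffices to construct the functions on $S$ and extend them homogeneously.

(i) By 3.4, $\cL r^a\ge cr^{a-2}>0$ on $S\cap\{r\ge r_1\}$ for some $r_1$. Take a smooth convex $\Phi$ with $\Phi(t)=0$ for $t\le r_1^a$, $\Phi'(t)>0$ for $t>r_1^a$, and $\Phi'(t)=1$ for $t\ge(2r_1)^a$. Then $\cL\Phi(r^a)\ge c\,\Phi'(r^a)r^{a-2}$. By solving a Dirichlet problem and cutting off, find $\chi_0\in C_c^\infty(S)$ with $\cL\chi_0=1$ on $\{r\le2r_1\}$. For small $\eps>0$ we get $\cL(\Phi(r^a)+\eps\chi_0)\ge c'r^{a-2}$ on $S$, with $c'>0$. Now add a constant and multiply by $1/c'$.

(ii) By 3.4, $G\cL r^2\le\frac12$ on $S\cap\{r\ge r_1\}$ for some $r_1$. Let $g(r)$ vanish for $r\le r_1$ and increase to the constant value $G$, so slowly that $r|g'|+r^2|g''|$ is small. Then $\cL(r^2g)\le g\cL r^2+C(r|g'|+r^2|g''|)\le1$.
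\end{proof}

\section{Growth estimates for $u$}

\begin{state}{4.1 Lemma.}
Let $V_k\in\cV$, $M_k=\spt V_k$, and $X_k=(x_k,0)\in M_k$ with $|x_k|=1$. Put $u_k=u-u(X_k)$ on $M_k$. After passing to a subsequence, $X_k\to X_\infty$ and one of the following holds.

{\rm(a)} $X_\infty\in U$, and the $u_k$ are uniformly bounded on bounded sets.

{\rm(b)} $X_\infty\in\C$ and $V_k\to|\C|$. Viewed as functions on $\C$, the $u_k$ converge locally uniformly to $(1-\gamma)^{-1}\log h$, where $h\,r^\gamma\varphi$ is a positive Jacobi field on $\C$ and $h(X_\infty)=1$.

Suppose in addition that $\delta_k\to0$, and that $u_k\le\delta_k$ on $M_k\cap B_{1/\delta_k}$ for all $k$, or $u_k\ge-\delta_k$ there for all $k$. Then $M_k$ is smooth near $X_k$ for large $k$. Moreover $u_k\to0$ uniformly on bounded sets in case {\rm(a)}, and $h\equiv1$ in case {\rm(b)}.
\end{state}

\begin{proof}
Apply 2.3. If $X_\infty\in U$, the limit $V$ belongs to $\cV$, and (a) follows from the Hausdorff convergence. Under the additional hypothesis, $\spt V$ lies on one side of the leaf through $X_\infty$. By 2.1(b) and the equality of densities, $V$ is that leaf. The remaining claims follow from Hausdorff convergence and Allard's regularity theorem.

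If $X_\infty\in\C$, then $V_k\to|\C|$ and $\lambda_k=\lambda(X_k)\to0$. Put $c_k=\lambda_kv_S(\omega_0/\lambda_k)$. By 3.1, for each $t>0$ the graph function of $t\lambda_kS\times\R^\ell$, divided by $c_k$, converges to $t^{1-\gamma}r^\gamma\varphi$. The graph function of $M_k$ agrees with that of $\lambda_kS\times\R^\ell$ at the point below $X_k$. So by Harnack's inequality, after division by $c_k$, it subconverges to a positive Jacobi field $hr^\gamma\varphi$ with $h(X_\infty)=1$. Comparing the two limits for each $t$ gives $e^{u_k}\to h^{1/(1-\gamma)}$. Under the additional hypothesis, the Jacobi field $(h-1)r^\gamma\varphi$ has one sign and vanishes at $X_\infty$, so it vanishes identically.
\end{proof}

From now until the end of \S6 we fix $V\in\cV$ and write $M=\spt V$. By scaling and 4.1, for each $L\geq 1$,
\[
|u(X)-u(X')|\le C(L)\quad\text{if }X,X'\in M,\ \ L^{-1}|x|\le|x'|\le L|x|,\ \ |y-y'|\le L|x|. \tag*{4.2}
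\]
Given $X=(x,y)\in M$ and a large value of $t/|x|$, the rescaling $t^{-1}(M-(0,y))$ comes close to the origin. By 2.3 it is therefore close to $\C$. So there is a constant $K_0$ such that, for $t\ge K_0|x|$, we can choose
\[
Y_t(X)=(x_t,y)\in M\quad\text{with }|x_t|=t,
\]
and $\lambda(Y_t(X))/t\to0$ uniformly as $t/|x|\to\infty$. Put
\[
\vartheta_0=(\gamma^+-\gamma)/(1-\gamma)\in[0,1).
\]

\begin{state}{4.3 Lemma.}
For each $\vartheta>\vartheta_0$ there is $C$ such that
\[
u(Y_t(X))\le u(X)+\vartheta\log(t/|x|)+C\qquad\text{for all }X\in M,\ t\ge K_0|x|.
\]
\end{state}

\begin{proof}
Choose $\gamma'>\gamma^+$ with $(\gamma'-\gamma)/(1-\gamma)<\vartheta$. We claim that every positive Jacobi field $v$ on $\C$ satisfies
\[
v(L\omega,0)\le C(\gamma')L^{\gamma'}v(\omega',0)\qquad\text{for }L\ge2,\ \omega,\omega'\in\Sigma. \tag{1}
\]
For $K=K(\gamma')$ large, the function
\[
v_0=(r/L)^{\gamma'}\varphi\prod_{j=1}^\ell\cos\frac{y_j}{KL}
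\]
is a subsolution of the Jacobi equation on $\C\cap\{r\le L,\ |y_j|\le\pi KL/2\}$. The function $v+\eps r^{(2-n)/2}\varphi$ is a positive supersolution. The quotient of $v_0$ by it tends to zero as $r\to0$ and vanishes where some $|y_j|=\pi KL/2$. So the quotient is largest on $\{r=L\}$, where $v\ge c\,v(L\omega,0)$ by Harnack's inequality. Letting $\eps\to0$ proves (1).

Thus in 4.1(b) we have $h(L\omega,0)\le CL^{\gamma'-\gamma}h(\omega',0)$. Fix $L$ large. It follows that $u(Y_{Lt}(X))\le u(Y_t(X))+\vartheta\log L$ whenever $t/|x|$ exceeds a suitable constant. Iterate this, using 4.2 for the first and last steps.
\end{proof}

Fix a point $X_*\in M$, and translate so that $y_*=0$. For $R\ge R_0=2+K_0|x_*|$ put $u_*(R)=u(Y_R(X_*))$. By 4.2 there is a constant $p_0$ such that
\[
\begin{gathered}
|u(X)-u_*(R)|\le C(L)\quad\text{if }X\in M,\ |x|\ge R/L,\ |X|\le LR,\\
|u_*(R')-u_*(R)|\le p_0\log(R'/R)+C\quad\text{if }R'\ge R .
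\end{gathered}\tag*{4.4}
\]
By 4.3 and 4.4, for each $\vartheta>\vartheta_0$,
\[
u_*(R)\le u(X)+\vartheta\log(R/|x|)+C\qquad\text{if }X\in M\cap B_R. \tag*{4.5}
\]
Take $\vartheta<1$ and $R=R_0+|X|$, and use $u(X)\le\log|x|$. This gives $(1-\vartheta)u(X)\ge u_*(R)-\vartheta\log R-C$. After increasing $p_0$ we conclude that
\[
-p_0\log(2+|X|)-C\le u(X)\le\log|X|\qquad\text{on }M. \tag*{4.6}
\]

To prove Theorem 1.5 it remains to show that $u$ is constant on $M$. The constancy theorem and $\Theta(V)=\Theta(|\C|)$ then identify $V$ with a leaf.

\section{Proof of Theorem 1.5 when $m>0$}

Let $\chi$ be as in 3.6(i) with $a=2$, and fix $p>p_0+1$. For $R\ge R_0$ and a large constant $K$, put
\[
w=R^2+|X|^2,\qquad \Psi=\tfrac p2\log w-K\chi/w .
\]
In the region $r\le\sqrt w/K$, 3.2 and 3.4 give
\[
|D\Psi|^2\le\frac Cw,\qquad |D^2\Psi|+\frac{|D_x\Psi|}r\le\frac{CK}w,\qquad \psi|D\Psi|\le\frac CK,\qquad \cL\Psi\le\frac{C-K}w,
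\]
with $C$ independent of $K$ and $R$. So for $0<\eps\le1$ we have there
\[
E(\pm\eps\Psi)\le C\eps/w,\qquad \cQ(-\eps\Psi)\ge\eps(K-C)/w,\qquad \cQ(\eps\Psi)\le-\eps(K-C)/w .
\]
Fix $K$ large. Then 3.5(ii) shows that
\[
\text{all local minima of $u+\eps\Psi$ and local maxima of $u-\eps\Psi$ on $M$ lie in $\{r>\sqrt w/K\}$.}\tag*{5.1}
\]
Note also that $\Psi-p\log\sqrt w$ is bounded independently of $R$.

By 4.6, $u+\Psi$ attains its minimum on $M$ at some point $X$. Put $R'=\sqrt{w(X)}\ge R$. For each $X_0\in M\cap B_R$, 5.1 and 4.4 give
\[
u(X_0)\ge u(X)+p\log(R'/R)-C\ge u_*(R')+p\log(R'/R)-C\ge u_*(R)-C .
\]
The maximum of $u-\Psi$ gives $u(X_0)\le u_*(R)+C$ in the same way. As $C$ does not depend on $R$, $u$ is bounded on $M$.

Now let $\eps\in(0,1]$, and choose $X_0\in M$ with $u(X_0)\le\inf_Mu+\eps$. For $R\ge R_0+|X_0|$, a minimum point $X$ of $u+\eps\Psi$ satisfies
\[
u(X)+\eps p\log\bigl(\sqrt{w(X)}/R\bigr)\le\inf_Mu+C\eps .
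\]
Hence $|X|\le CR$ and $u(X)\le\inf_Mu+C\eps$, while $|x|\ge R/K$ by 5.1. Let $R\to\infty$, with $\eps\to0$ sufficiently slowly, and rescale about these points. We are in case (b) of 4.1, with the additional hypothesis, so $u_*(R)\to\inf_Mu$. The same argument with $u-\eps\Psi$ gives $u_*(R)\to\sup_Mu$. Thus $u$ is constant on $M$. \qed

\section{Proof of Theorem 1.5 when $m\le0$}

Since $n+2\gamma^+\ge2$, we now have
\[
\gamma=\gamma^-,\qquad \beta:=\gamma^+-\gamma=2-m\ge2,\qquad \vartheta_0=\beta/(1-\gamma).
\]
For $0<\delta<\frac14$, call $X\in M$ a \emph{$(\delta,\rho)$-maximum} if
\[
|x|\le\delta\rho\qquad\text{and}\qquad u\le u(X)+\delta\ \text{ on }M\cap B_\rho(X).
\]
Define a \emph{$(\delta,\rho)$-minimum} in the same way, with $u\ge u(X)-\delta$.

We first show that $u$ takes nearly the same value at a maximum and a minimum which are close together. The proof is a two-point argument in the manner of Ishii and Lions \cite{IL90}, with the reflection coupling of \cite{LR86} in the variable $y$. The other four lemmas serve to produce such a pair of points.

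\begin{state}{6.1 Lemma.}
For each $\eps>0$ there is $\delta\in(0,\eps)$ with the following property. If $X^+$ is a $(\delta,\rho)$-maximum, $X^-$ is a $(\delta,\rho)$-minimum and $|X^+-X^-|\le\delta\rho$, then $u(X^+)\le u(X^-)+\eps$.
\end{state}

\begin{proof}
Suppose this fails along a sequence $\delta\to0$, whose index we suppress. Rescale and translate so that $\rho=1$ and $y^+=0$. On $M\cap B_{1/2}$ we have $u(X^-)-\delta\le u\le u(X^+)+\delta$ and $\lambda\le3\delta$. Let $\chi=\chi_4$ be as in 3.6(ii), so that $|\chi-4r^2|\le C\lambda^2$. Put
\[
w(X,X')=|y-y'|^2+\chi(x)+\chi(x'),\qquad \Omega=w^{1/4}+|y|^2 ,
\]
and let $(X,X')$ maximize
\[
Z=u(X)-u(X')-\sqrt\delta\,\Omega(X,X')
\]
on $(M\cap B_{1/2})^2$. Comparison with $(X^+,X^-)$, where $\Omega=O(\sqrt\delta)$, gives
\[
\Omega(X,X')=O(\sqrt\delta),\qquad u(X)=u(X^+)+O(\delta),\qquad u(X')=u(X^-)+O(\delta).
\]
In particular $X,X'\to0$ and $w\to0$. The additional hypothesis of 4.1 therefore holds for the rescalings about $X$ and about $X'$, and $M$ is smooth near both points. Moreover
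\[
\lambda(X')^2\le\lambda(X)^2=o(w). \tag{1}
\]
Indeed, if $w\le C\lambda(X)^2$ along a subsequence, then $|x|+|x'|+|y-y'|\le C\lambda(X)$. We are then in case (a) of 4.1 at $X$, and so $u(X)-u(X')\to0$. This contradicts $u(X^+)-u(X^-)>\eps$.

By (1), $|Dw|\le C\sqrt w$. So $f=\sqrt\delta\,\Omega(\cdot,X')$ satisfies, at $X$,
\[
\psi|Df|\to0,\qquad E(f)+|Df|^2=o(\sqrt\delta\,w^{-3/4}). \tag{2}
\]
The same holds for $f'=-\sqrt\delta\,\Omega(X,\cdot)$ at $X'$. The tangent planes of $M$ at these points are $P=D(u-f)^\perp$ and $P'=D(u-f')^\perp$.

Choose orthonormal bases $e_1,\dots,e_N$ and $e'_1,\dots,e'_N$ for the tangent planes of the leaves at $X$ and $X'$ as follows. For $i\le n$ the vectors $e_i,e_i'$ lie in $\R^{n+1}\times\{0\}$. For $n<j<N$ we take $e_j=e'_j$. Finally $e_N=-e_N'$, and $(0,y-y')$ is a multiple of $e_N$. Let $\mathcal E$ consist of the vectors $(e_i,0)$ and $(0,e_i')$ for $i\le n$, together with $(e_j,e_j')$ for $j>n$. Set
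\[
\cH F=\sum_{e\in\mathcal E}D^2F(e,e)+2\nabla\log\psi(X)\cdot\nabla_XF+2\nabla\log\psi(X')\cdot\nabla_{X'}F .
\]
By 3.5(i), $P$ and $P'$ have orthonormal bases within $o(1)$ of the chosen ones. Form the corresponding family $\tilde{\mathcal E}$ of tangent vectors to $M\times M$, and add up the second derivatives of $Z$ along the geodesics with these initial velocities. The second fundamental form terms cancel because $M$ is minimal, so
\[
\tr_PD^2u(X)-\tr_{P'}D^2u(X')-\sqrt\delta\sum_{e\in\tilde{\mathcal E}}D^2\Omega(e,e)\le0 .
\]
By 3.5(i), (2) and $|D^2\Omega|\le Cw^{-3/4}$, this implies
\[
\cH\Omega\ge-o(w^{-3/4}). \tag{3}
\]
On the other hand $\cH w=\cL\chi(x)+\cL\chi(x')+8\le10$. By 3.2, 3.4 and (1),
\[
\sum_{e\in\mathcal E}(D_ew)^2=|\nabla\chi(x)|^2+|\nabla\chi(x')|^2+16|y-y'|^2\ge16w-C\lambda(X)^2=(16-o(1))w .
\]
Hence $\cH\Omega\le\frac14w^{-3/4}\bigl(10-\frac34\cdot16+o(1)\bigr)+2\ell$. Since $w\to0$, this contradicts (3).
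\end{proof}

\begin{state}{6.2 Lemma.}
For each $\delta\in(0,\frac14)$ there is $\delta'\in(0,\delta)$ with the following property. If $X$ is a $(\delta',\rho)$-maximum and $Z$ is a point of the axis with $|Z-X|\le\rho/4$, then $u\ge u(X)-\delta$ at some point of $M\cap B_{\delta\rho}(Z)$.
\end{state}

\begin{proof}
Scale so that $\rho=1$, and let $w=|\cdot-Z|^2$. On $M\cap\{\delta^2\le w\le\frac14\}$ we have $\psi\le C\delta'$. So for small $\delta'$ we have $\cL w\le C$ and $|\nabla w|^2=4(w-\psi^2)\ge2w$ there. Put $f=-\eps w^{-p}$. Choose $p$ large, then $\eps<\delta^{2p+1}$ small, and then $\delta'<\eps$ small. On this set we obtain
\[
\cL f\le-2\eps,\qquad |\nabla f|^2+E(f)\le C(\delta,p)\,\eps^2 .
\]
By 3.5(ii), $u-f$ has no interior maximum there.

If the lemma fails, then $X$ belongs to this set, and $u-f\ge u(X)+16^p\eps$ at $X$. But $u-f\le u(X)$ where $w=\delta^2$, and $u-f\le u(X)+\delta'+4^p\eps$ where $w=\frac14$. So the maximum is interior, a contradiction.
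\end{proof}

\begin{state}{6.3 Lemma.}
There are $p,L\ge1$, and for each $\delta\in(0,\frac14)$ there is $\kappa\in(0,1)$, with the following property. Let $X_0\in M$ and $\Lambda\ge0$, and let $\rho$ be large enough, depending on $\delta,X_0,\Lambda$. Then for each point $Z=(0,z)$ with $|z|\le\Lambda\rho$ there is a $(\delta,\kappa\rho)$-minimum $X\in B_{L\rho}(Z)$ with
\[
u(X)\le c_0:=u(X_0)+p\log(1+\Lambda)+1 .
\]
\end{state}

\begin{proof}
Fix $p>p_0+1$ with $p(n+2)\ge2\ell$. For a large $G$, put
\[
w=\rho^2+|y-z|^2+\chi_{G+p/2}-\tfrac p2r^2 .
\]
The last term is chosen to cancel the coefficient $b$ in $\cQ$, whose sign we do not know. By 3.4 and 3.6(ii),
\[
\cL w\le2\ell+1-p(n+2)+2pb\le1+2pb. \tag{1}
\]
Below, $O(1)$ and $o(1)$ refer to $\rho\to\infty$ with $G,X_0,\Lambda$ fixed, and $C$ is independent of $G,X_0,\Lambda$. On $M'=M\cap\{u\le c_0+1\}$ the functions $\lambda$ and $\psi$ are bounded, so
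\[
w=\rho^2+|y-z|^2+Gr^2+O(1),\qquad |\nabla w|^2=4|y-z|^2+4G^2r^2+O(1). \tag{2}
\]
By 4.6, $u+\frac p2\log w$ attains its minimum on $M'$ at some point $X$. Comparison with $X_0$ gives $u(X)\le c_0$ for large $\rho$, so $X$ is a local minimum on $M$. For $f=-\frac p2\log w$ we have $\psi|Df|=o(1)$ and $E(f)=o(1)/w$ at $X$. Hence 3.5(ii) gives
\[
\bigl(1+\tfrac p2b\bigr)|\nabla w|^2/w\le\cL w+o(1).
\]
Substituting (1) and (2), we find
\[
3+(4+2pb)\,G(G-1)\,r^2/w\le(4+2pb)\,\rho^2/w+o(1).
\]
By 3.2, either $b\ge0$ at $X$, or $r\le C\lambda=O(1)$ there. In both cases
\[
3+4G(G-1)r^2/w\le C\rho^2/w+o(1).
\]
Therefore $w(X)\le C\rho^2$ and $|x|\le C\rho/G$. The first bound gives $X\in B_{L\rho}(Z)$ for a fixed $L$.

Put $\kappa=G^{-3/4}$, so that $|x|\le CG^{-1/4}\kappa\rho$. For $X'\in M'\cap B_{\kappa\rho}(X)$, (2) gives $w(X')\le w(X)+CG^{-1/2}\rho^2$, and hence $u(X')\ge u(X)-CG^{-1/2}$. This inequality is trivial for $X'\in M\setminus M'$. It remains to take $G=G(\delta)$ large.
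\end{proof}

Locally, $u$ can be much larger away from the axis than near it, because of the Jacobi field $r^{\gamma^+}\varphi$. The next lemma shows that this field cannot govern the growth of $u_*$.

\begin{state}{6.4 Lemma.}
There is $\vartheta_1\in(0,\vartheta_0)$ such that $u_*(R)\le\vartheta_1\log R+C$ for all large $R$.
\end{state}

\begin{proof}
Fix $a>\beta$, let $\chi$ be as in 3.6(i), and let $\eps>0$ be small. Apply 6.3 with $Z=0$ and $\delta=\eps/16$. For all large $R$ it gives an $(\eps/16,\rho)$-minimum $X_1$, with $\rho=\kappa R$, $|X_1|\le LR$ and $u(X_1)\le C$. Put
\[
\lambda_1=\lambda(X_1),\qquad r_1=c\rho\,(\lambda_1/\rho)^{1-2/a},\qquad Q=\{r\le r_1,\ |y-y_1|\le\rho/2\}.
\]
Here $c\in(0,\frac14)$ is a constant, independent of $\eps$ and $R$, so small that $2^a\ell\lambda_1^{2-a}|\chi|\le\rho^2/16$ on $Q\cap U$. We claim that
\[
\text{there is }X_2\in M\cap B_\rho(X_1)\text{ with }|x_2|\ge r_1\text{ and }u(X_2)\le u(X_1)+1. \tag{1}
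\]
We may assume $|x_1|<r_1$, in which case $Q\subset B_\rho(X_1)$. Let $X_2$ minimize $u-f$ on $M\cap Q$, where
\[
f=\eps\rho^{-2}\bigl(2^a\ell\lambda_1^{2-a}\chi-|y-y_1|^2\bigr).
\]
The minimum is at most $u(X_1)+\eps/16$, whereas $u-f\ge u(X_1)+\eps/8$ where $|y-y_1|=\rho/2$. On $M\cap Q$ we have $r\ge\lambda\ge\lambda_1/2$. So $\tau=2^a\ell\lambda_1^{2-a}r^{a-2}\rho^{-2}$ satisfies $\tau\ge4\ell\rho^{-2}$ and $r^2\tau\le C$. It follows that
\[
\cL f\ge\eps\tau/2,\qquad \psi|Df|\le C\eps,\qquad |Df|^2+E(f)\le C\eps^2\tau .
\]
For a small fixed $\eps$, 3.5(ii) excludes an interior minimum. Hence $|x_2|=r_1$, and (1) follows.

Choose $\vartheta>\vartheta_0$ with $\vartheta_1=\vartheta(1-2/a)<\vartheta_0$. By (1), 4.4 and 4.5,
\[
u_*(R)\le u(X_1)+\vartheta\log(R/r_1)+C\le\vartheta_1\log R+(1-\vartheta_1)u(X_1)+C .
\]
Since $\vartheta_1<1$ and $u(X_1)\le C$, the lemma follows.
\end{proof}

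\begin{state}{6.5 Lemma.}
For each $\delta\in(0,\frac14)$ there are $(\delta,\rho_k)$-maxima $X_k$ such that $\rho_k\to\infty$, $|X_k|/\rho_k$ is bounded, and $u(X_k)\to\sup_Mu\in(-\infty,\infty]$.
\end{state}

\begin{proof}
Fix $\vartheta\in(\vartheta_1,\vartheta_0)$, and write $w=R^2+|X|^2$.

Suppose first that $u-\vartheta\log(2+|X|)$ is not bounded above on $M$. Then there are $R=R_k\to\infty$ such that $u\ge\vartheta\log R_k$ at some point of $M\cap\partial B_{R_k}$. Let $X_k$ maximize $u-\log w$, which is possible by 4.6, and put $R_k'=\sqrt{w(X_k)}$. Then
\[
u(X_k)\ge\vartheta\log R_k+2\log(R_k'/R_k)-\log2\ge\vartheta\log R_k'-\log2 .
\]
By 6.4, $u(X_k)-u_*(R_k')\to\infty$, so $|x_k|/R_k'\to0$ by 4.4. Thus for large $k$ the point $X_k$ is a $(\delta,\delta R_k'/2)$-maximum, and $u(X_k)\to\infty$.

Suppose instead that $u\le\vartheta\log(2+|X|)+C$ on $M$. Fix $a$ with $(1-\gamma)\vartheta<a<\beta$. For a small $\kappa>0$ put
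\[
G=\tfrac\delta2(2\kappa)^{-a},\qquad W=w^{a/2}+Gr^a,\qquad f=(1-\gamma)^{-1}\log W .
\]
Then $u-f$ attains its maximum on $M$ at a point $X=X(R)$. We claim that $s=r/\sqrt w\le\delta\kappa$ at $X$ for all large $R$.

If not, then $s\in[\delta\kappa,1]$ along a sequence $R\to\infty$. Since $\C$ is the tangent cone of $M$ at infinity, $r/\lambda\to\infty$ along this sequence. By 3.2 and 3.4 we then have $\psi|Df|\to0$, $E(f)=o(1)/w$, and
\[
(1-\gamma)W\cQ f=\cL W+o(w^{a/2-1})\le\bigl(C-a(\beta-a)Gs^{a-2}+o(1)\bigr)w^{a/2-1},
\]
with $C$ independent of $\kappa$. But $Gs^{a-2}\ge G\min\{1,(\delta\kappa)^{a-2}\}$, which tends to infinity as $\kappa\to0$. For a small fixed $\kappa$ this contradicts 3.5(ii), and the claim is proved.

Put $\rho=\kappa\sqrt{w(X)}$. On $B_\rho(X)$ we have $W/W(X)\le(1+\kappa)^a+G(2\kappa)^a\le1+\delta$, if $\kappa$ is small. So $X$ is a $(\delta,\rho)$-maximum, with $|X|\le\rho/\kappa$. Finally, for each fixed $X_0\in M$,
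\[
u(X)\ge u(X_0)+f(X)-f(X_0)\ge u(X_0)-o(1)\qquad\text{as }R\to\infty,
\]
because $W(X)\ge R^a$ and $W(X_0)=(1+o(1))R^a$.
\end{proof}

We can now show that $u$ is bounded. Choose the constants in the following order.
\begin{itemize}
\item Take $\delta<\frac18$ as in 6.1 with $\eps=1$.
\item Take $L,\kappa$ as in 6.3 for $\delta/2$, and put $\eta=\kappa/(8L)$.
\item Take $\delta'$ as in 6.2 for $\delta\eta/2$.
\item Take $X_k,\rho_k$ as in 6.5 for $\delta'$.
\end{itemize}
Let $X_0\in M$ be arbitrary. Apply 6.3 with centre $(0,y_k)$ and radius $\rho_k/(8L)$. For large $k$ we get a $(\delta/2,\eta\rho_k)$-minimum $X_k^-\in B_{\rho_k/8}((0,y_k))$ with
\[
u(X_k^-)\le u(X_0)+C,
\]
where $C$ is independent of $X_0$ and $k$. The point $(0,y_k^-)$ is within $\rho_k/4$ of $X_k$. So 6.2 gives $X_k^+\in M$ within $\delta\eta\rho_k/2$ of it, with $u(X_k^+)\ge u(X_k)-\delta\eta/2$. Then $X_k^+$ is a $(\delta,\eta\rho_k)$-maximum and $|X_k^+-X_k^-|\le\delta\eta\rho_k$. By 6.1, $u(X_k)\le u(X_0)+C+2$. Letting $k\to\infty$ gives $\sup_Mu\le u(X_0)+C+2$ for every $X_0\in M$, so $u$ is bounded.

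Finally, given $\eps>0$, take $\delta$ as in 6.1. Choose $X^\pm\in M$ with $u(X^+)\ge\sup_Mu-\delta$ and $u(X^-)\le\inf_Mu+\delta$. These points satisfy the hypotheses of 6.1 for all large $\rho$. Hence $\sup_Mu-\inf_Mu\le3\eps$, and $u$ is constant. This completes the proof of Theorem 1.5. \qed

\section{Proof of Theorem 1.6}

In this section $M$ is as in Theorem 1.6, and $\nabla,\Delta$ are taken on $M$. We use the following results of Schoen and Simon \cite{SS81}. The set $\sing M$ has dimension at most $N-7$. Each sequence $M_k=R_k^{-1}M$ with $R_k\to\infty$ has a subsequence converging to a cone whose singular set has dimension at most $N-7$, and the convergence is smooth and sheeted on the regular part $\Gamma$ of the cone.

By 2.1(c), $\Gamma$ is connected, since each of its components is stationary and has $0$ in its closure. So the limit is $q|\Gamma|$ for an integer $q\ge1$. Both $M$ and $\Gamma$ are two-sided, because the complements of their singular sets are simply connected. Thus, over an exhaustion of $\Gamma$ by compact sets, $M_k$ consists of $q$ ordered graphs, which we call sheets.

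Cover a compact part of $\sing M$ by finitely many balls $B_{s_i}(X_i)$ with $\sum s_i^{N-4}$ small. This gives Lipschitz cut-off functions $0\le\eta_j\le1$ which vanish near that part, tend to $1$ pointwise on $M$, and satisfy $|\nabla\eta_j|^2\le C\sum s_i^{-2}\mathbf 1_{B_{2s_i}(X_i)}$. In particular $\int_M|\nabla\eta_j|^2\to0$, and the same construction applies to $\Gamma$. If $h$ is bounded and harmonic on $M\cap\breve B_R$, these functions justify the Caccioppoli inequality
\[
\int_{M\cap B_s(X)}|\nabla h|^2\le Cs^{N-2}\sup h^2\qquad\text{for }B_{2s}(X)\subset\breve B_R .
\]
It follows that $\int|\nabla h|^2|\nabla\eta_j|^2\to0$ on smaller balls. This allows us to ignore $\sing M$ in the integrations by parts below.

The first lemma combines Bochner's formula with stability, as in \cite{SY76} and \cite{CSZ97}.

\begin{state}{7.1 Lemma.}
If $h$ is bounded and harmonic on $M\cap\breve B_R$, and $T\subset M\cap B_{R/2}$ is measurable, then
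\[
\int_T|\nabla h|^2\le C(N)\bigl(R^{-N}\mu(T)\bigr)^{2/N}\int_{M\cap\breve B_R}|\nabla h|^2 .
\]
\end{state}

\begin{proof}
Let $g=|\nabla h|$. The Bochner formula and the Gauss equation give $\frac12\Delta g^2\ge|\nabla^2h|^2-|A_M|^2g^2$. Multiply by $\zeta^2$, integrate, and add 1.1 for the test function $\zeta g$. The result is
\[
\int\zeta^2\bigl(|\nabla^2h|^2-|\nabla g|^2\bigr)\le\int g^2|\nabla\zeta|^2 .
\]
Since $h$ is harmonic, $|\nabla^2h|^2\ge\frac N{N-1}|\nabla g|^2$. Hence $\int|\nabla(\zeta g)|^2\le C\int g^2|\nabla\zeta|^2$. By the Sobolev inequality \cite{MS73},
\[
\|g\|^2_{L^{2N/(N-2)}(M\cap B_{R/2})}\le CR^{-2}\int_{M\cap\breve B_R}g^2 ,
\]
and H\"older's inequality finishes the proof.
\end{proof}

Write $e_h(R)=R^{2-N}\int_{M\cap\breve B_R}|\nabla h|^2$, and use the same notation on $M_k$ and on $\Gamma$.

\begin{state}{7.2 Lemma.}
There are $R_1>0$ and $\theta<1$ such that $e_h(R/2)\le\theta\,e_h(R)$ whenever $R\ge R_1$ and $h$ is bounded and harmonic on $M\cap\breve B_R$.
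\end{state}

\begin{proof}
Otherwise, after rescaling, there are $M_k\to q|\Gamma|$ as above and bounded harmonic functions $h_k$ on $M_k\cap\breve B_1$ with $e_{h_k}(1)=1$ and $e_{h_k}(\frac12)\ge1-1/k$. Subtract a constant on each sheet and pass to a subsequence. The restrictions of $h_k$ to the sheets then converge locally smoothly to harmonic functions $H_1,\dots,H_q$ on $\Gamma\cap\breve B_1$. By 7.1, no energy in $B_{1/2}$ is lost in the limit. Hence
\[
\sum_je_{H_j}(1)\le1\le\sum_je_{H_j}(\tfrac12),
\]
and some nonconstant $H=H_j$ satisfies $e_H(\frac12)\ge e_H(1)$.

We have
\[
\int_\Gamma\nabla H\cdot\nabla\phi=0 \tag{1}
\]
for every locally Lipschitz $\phi$ on $\Gamma\cap\breve B_1$ which has finite energy and vanishes near $\partial B_1$. To see this, test with the product of $\eta_j$ and a truncation of $\phi$, let $j\to\infty$, and then remove the truncation. So $H$ minimizes energy under such variations.

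These variations include the radial ones $H\bigl((1+t\zeta(|X|))X\bigr)$, because $\Gamma$ is a cone. Differentiating at $t=0$ gives the usual monotonicity identity
\[
e_H(1)-e_H(\tfrac12)=2\int_{\Gamma\cap\breve B_1\setminus B_{1/2}}|X|^{-N}(X\cdot\nabla H)^2 .
\]
Hence $X\cdot\nabla H=0$ on this annulus. Now take $\phi=\zeta(|X|)\arctan H$ in (1), with $\zeta\ge0$ supported in $(\frac12,1)$. This shows that $H$ is constant on the annulus. By unique continuation $H$ is constant, a contradiction.
\end{proof}

Now let $M_k=R_k^{-1}M\to q|\Gamma|$. Define $f_k$ on $M_k\cap B_2$ to be the cut-off function $\eta_{j(k)}$ of $\Gamma$ on the first sheet, and zero elsewhere. If $j(k)\to\infty$ slowly enough, then $f_k$ is locally Lipschitz and its energy tends to zero. Let $h_k$ minimize energy in $f_k+W_0^{1,2}(M_k\cap\breve B_2)$. Then $h_k$ is harmonic, $0\le h_k\le1$, and its energy tends to zero. By the Sobolev inequality, $h_k-f_k\to0$ in $L^2$.

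Scale back, so that $h_k$ is defined on $M\cap\breve B_{2R_k}$. Write $I_F(t)=\omega_N^{-1}t^{-N}\int_{M\cap B_t}F$ and $\Theta=\Theta(|M|)$. We have shown that
\[
I_{h_k}(R_k)\to\Theta/q,\qquad I_{h_k(1-h_k)}(R_k)\to0,\qquad e_{h_k}(R_k)\to0. \tag*{7.3}
\]
By 7.2 there is $\alpha>0$ such that $e_{h_k}(t)\le C(t/R_k)^\alpha e_{h_k}(R_k)$ for $R_1\le t\le R_k$. Therefore
\[
\int_{R_1}^{R_k}e_{h_k}(t)\,\frac{dt}t\to0, \tag*{7.4}
\]
and $\nabla h_k\to0$ locally in $L^2$. Since $M$ is connected, a subsequence of $h_k$ converges locally uniformly on $M$ to a constant $c$.

For $R_1\le\rho<R_k$ we use the weighted monotonicity formula
\[
\omega_N\bigl(I_F(R_k)-I_F(\rho)\bigr)=\int_{M\cap B_{R_k}\setminus B_\rho}F\,\frac{|X^\perp|^2}{|X|^{N+2}}+\frac12\int_\rho^{R_k}t^{-N-1}\int_{M\cap B_t}(t^2-|X|^2)\,\Delta F\,d\mu\,dt .
\]
If $0\le F\le1$, the first term on the right lies between $0$ and $\omega_N(\Theta-I_1(\rho))$. The second term vanishes for $F=h_k$. For $F=h_k(1-h_k)$ we have $\Delta F=-2|\nabla h_k|^2$, so the second term tends to zero by 7.4. Let $k\to\infty$ and then $\rho\to\infty$, using 7.3. The two choices of $F$ give
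\[
c=1/q\qquad\text{and}\qquad c(1-c)=0 .
\]
Hence $q=1$. \qed

\section{Proof of Theorem 1.4}

Let $M'$ be a connected component of $M$. The cut-off functions of \S7 show that $|M'|$ is stationary, so $M'$ is itself a stable minimal hypersurface of finite density. By 2.2 its tangent cone at infinity is a multiple of $|\C|$, and by Theorem 1.6 this multiple is one. Thus $\Theta(|M'|)=\Theta(|\C|)$.

Since $M'\subset U$, Theorem 1.5 shows that $\C_0$ is minimizing in $\overline U_+$ and that $|M'|=|\lambda S\times\R^\ell|$ for some $\lambda>0$. Each component contributes $\Theta(|\C|)$ to the density of $M$, so by 1.2 there are only finitely many. \qed

\begin{thebibliography}{NNS26}

\bibitem[All72]{All72} W.~K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. \textbf{95} (1972), 417--491.

\bibitem[CSZ97]{CSZ97} H.-D. Cao, Y. Shen and S. Zhu, \emph{The structure of stable minimal hypersurfaces in $\R^{n+1}$}, Math. Res. Lett. \textbf{4} (1997), 637--644.

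\bibitem[ES24]{ES24} N. Edelen and G. Sz\'ekelyhidi, \emph{A Liouville-type theorem for cylindrical cones}, Comm. Pure Appl. Math. \textbf{77} (2024); arXiv:2301.05967.

\bibitem[HS85]{HS85} R. Hardt and L. Simon, \emph{Area minimizing hypersurfaces with isolated singularities}, J. Reine Angew. Math. \textbf{362} (1985), 102--129.

\bibitem[IL90]{IL90} H. Ishii and P.-L. Lions, \emph{Viscosity solutions of fully nonlinear second-order elliptic partial differential equations}, J. Differential Equations \textbf{83} (1990), 26--78.

\bibitem[Ilm96]{Ilm96} T. Ilmanen, \emph{A strong maximum principle for singular minimal hypersurfaces}, Calc. Var. Partial Differential Equations \textbf{4} (1996), 443--467.

\bibitem[Lin87]{Lin87} F.-H. Lin, \emph{Approximation by smooth embedded hypersurfaces with positive mean curvature}, Bull. Austral. Math. Soc. \textbf{36} (1987), 197--208.

\bibitem[Liu19]{Liu19} Z. Liu, \emph{Stationary one-sided area-minimizing hypersurfaces with isolated singularities}, arXiv:1904.02289.

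\bibitem[Loh18]{Loh18} J. Lohkamp, \emph{Minimal smoothings of area minimizing cones}, arXiv:1810.03157.

\bibitem[LR86]{LR86} T. Lindvall and L.~C.~G. Rogers, \emph{Coupling of multidimensional diffusions by reflection}, Ann. Probab. \textbf{14} (1986), 860--872.

\bibitem[LW22]{LW22} Y. Li and Z. Wang, \emph{Minimal hypersurfaces for generic metrics in dimension 8}, arXiv:2205.01047.

\bibitem[MS73]{MS73} J.~H. Michael and L. Simon, \emph{Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$}, Comm. Pure Appl. Math. \textbf{26} (1973), 361--379.

\bibitem[NNS26]{NNS26} R. Neumayer, M. Novack and A. Skorobogatova, \emph{Minimizing clusters with prescribed asymptotic geometry}, arXiv:2606.07468.

\bibitem[Sim21]{Sim21} L. Simon, \emph{A Liouville-type theorem for stable minimal hypersurfaces}, Ars Inven. Anal. (2021), Paper No. 5, 35 pp.

\bibitem[SS81]{SS81} R. Schoen and L. Simon, \emph{Regularity of stable minimal hypersurfaces}, Comm. Pure Appl. Math. \textbf{34} (1981), 741--797.

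\bibitem[SW89]{SW89} B. Solomon and B. White, \emph{A strong maximum principle for varifolds that are stationary with respect to even parametric elliptic functionals}, Indiana Univ. Math. J. \textbf{38} (1989), 683--691.

\bibitem[SY76]{SY76} R. Schoen and S.-T. Yau, \emph{Harmonic maps and the topology of stable hypersurfaces and manifolds with non-negative Ricci curvature}, Comment. Math. Helv. \textbf{51} (1976), 333--341.

\bibitem[Sze21]{Sze21} G. Sz\'ekelyhidi, \emph{Minimal hypersurfaces with cylindrical tangent cones}, preprint, 2021.

\bibitem[Wan24]{Wan24} Z. Wang, \emph{Mean convex smoothing of mean convex cones}, Geom. Funct. Anal. \textbf{34} (2024); arXiv:2202.07851.

\bibitem[Whi10]{Whi10} B. White, \emph{The maximum principle for minimal varieties of arbitrary codimension}, Comm. Anal. Geom. \textbf{18} (2010), 421--432.

\end{thebibliography}

\end{document}
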